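\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\fS}{\mathfrak S}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

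\title{On the liftability of unitary Deligne--Lusztig varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The totally isotropic $r$-dimensional subspaces of a Hermitian space over $\FF_{q^2}$ form a smooth projective Deligne--Lusztig variety. For Hermitian spaces of odd dimension, we prove that this variety lifts to characteristic zero if and only if $r=1$ or $r=q=2$. In all other cases its cohomology algebra is not that of any compact K\"ahler manifold. This settles the lifting problem for the components of the supersingular locus of $\mathrm{GU}(1,n-1)$ Shimura varieties at odd inert primes of good reduction. It also gives, in every positive characteristic, Fano varieties of Picard number one whose cohomology algebras do not occur in characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The lifting problem for Deligne--Lusztig varieties}
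A Deligne--Lusztig variety \cite{DL} is defined by prescribing the relative position of a flag and its image under Frobenius. Although the definition only makes sense in characteristic $p$, the variety may well lift to characteristic zero. For example, the Hermitian hypersurface
\begin{equation}\label{eq:fermat}
Z:\quad x_1^{q+1}+\cdots+x_n^{q+1}=0,
\end{equation}
where $q$ is a power of $p$, is a generalized Deligne--Lusztig variety for the finite unitary group $\UU_n(q)$. On the other hand, the standard compactification of Drinfeld's half-space does not lift in dimension at least three (\cite{AZ}, \cite{Langer}).

The lifting problem is particularly natural for the variety $X_{n,r}$ of $(r-1)$-planes contained in $Z$. By Vollaard--Wedhorn \cite{VW}, the varieties $X_{2d+1,d}$ with $q=p$ are the closed Bruhat--Tits strata of the supersingular locus for $\mathrm{GU}(1,n-1)$ at an odd inert prime. In particular they include its irreducible components. They are curves when $d=1$, and so they lift. When $d=2$, Cheng \cite{Cheng2} proved that the surface $X_{5,2}$ lifts if and only if $q=2$. As far as we know, the problem has remained open for all $d\ge3$. The purpose of this paper is to solve it for $X_{n,r}$, for every odd $n$, every $r$ and every $q$.

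\subsection{The main results}
Let $p$ be any prime and $k=\overline{\FF}_p$. Fix a prime $\ell\ne p$ and an isomorphism $\overline{\QQ}_\ell\cong\CC$. We write $H^*(Y)$ for the \'etale cohomology of a $k$-variety $Y$ with these coefficients.

A smooth proper $k$-variety $Y$ \emph{lifts to characteristic zero} if, after an extension of $k$, it is the closed fiber of a smooth proper scheme over a local domain of characteristic zero. Thus arbitrary ramification is allowed. We say that $Y$ is \emph{of K\"ahler type} if there is an isomorphism of graded algebras $H^*(Y)\cong H^*(M,\CC)$, where $M$ is a compact K\"ahler manifold or a smooth proper complex variety.

\begin{thmA}
Let $n$ be odd and $1\le r<n/2$. The following are equivalent.
\begin{enumerate}
\item $X_{n,r}$ lifts to characteristic zero.
\item $X_{n,r}$ is of K\"ahler type.
\item $r=1$, or $r=q=2$.
\end{enumerate}
\end{thmA}

In other words, only the hypersurfaces themselves and the varieties of lines on cubics lift. Theorem A is proved as Theorem \ref{thm:A}. For $X_{2d+1,d}$ the obstruction is birational: if $d\ge3$, or if $d=2$ and $q\ge3$, then no smooth proper model of its function field lifts (Corollary \ref{cor:birational}).

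The canonical bundle of $X_{n,r}$ is anti-ample when $n>r(q+1)$. So in every positive characteristic we obtain smooth Fano varieties of Picard number one which are not of K\"ahler type. We also obtain examples with trivial canonical bundle (Corollary \ref{cor:fano}). No smooth proper deformation of any of these varieties lifts, since the cohomology algebra is constant in such families.

All these statements follow from a rigidity property of one cup product map, proved as Theorem \ref{thm:B}. To state it, put
$$m:=n-2r,\qquad \nu:=\begin{cases}2,&q\ge3,\\3,&q=2.\end{cases}$$
Condition (3) of Theorem A fails exactly when $r\ge\nu$.

\begin{thmB}
Let $n$ be odd and $\nu\le r<n/2$. Let $W=H^m(X_{n,r})$, and let $K$ be the kernel of the cup product $\bigwedge^\nu W\to H^{\nu m}(X_{n,r})$. Then $W\neq0$, and the stabilizer of $K$ in $\SL(W)$ is finite.
\end{thmB}

\subsection{Novelty of the proof}

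\subsubsection{Theorem A}
The proof for $X_{5,2}$ in \cite{Cheng2} uses the Chern numbers of a surface of general type. The proofs for Drinfeld's half-space recover a configuration of linear subspaces from the exceptional divisors of a blow-up. Neither approach applies directly to the Fano members of our family, which have Picard number one. Non-liftable Fano varieties were found by Totaro \cite{Totaro} through the failure of Kodaira vanishing. We know of no earlier Fano example in the literature where the obstruction lies in the $\ell$-adic cohomology algebra.

Our argument uses no coherent cohomology and no deformation theory. A Hodge decomposition would give a one-parameter subgroup of $\SL(W)$ stabilizing $K$. This subgroup would be non-trivial because $m$ is odd, and Theorem B forbids it. The idea of obstructing Hodge structures by means of the cup product is due to Voisin (\cite{Voisin1}, \cite{Voisin2}). Hu and Zhang \cite{HZ} recently adapted her blow-up construction to produce a non-liftable variety whose $\QQ_\ell$-cohomology algebra has no $\QQ$-form. Their obstruction concerns the field of definition of the algebra, whereas ours concerns the algebra over $\overline{\QQ}_\ell$.

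\subsubsection{Theorem B}
The group $\PSU_n(q)$ acts on $W$ by a representation of the smallest possible dimension. It follows that a positive-dimensional algebraic subgroup of $\SL(W)$ containing $\PSU_n(q)$ must contain $\Sp(W)$. This step is a Clifford-theoretic argument of a familiar kind (see \cite{GT}), based on the bound of Landazuri--Seitz \cite{LS}. Symplectic symmetry leaves two possibilities: either $H^{\nu m}$ is very large, or every product of $2\nu-1$ elements of $W$ vanishes.

We exclude the first possibility by computing the cohomology groups from a formula of Lusztig. For $m=1$ these groups were determined by Muller \cite{Muller}; see also \cite{Cheng1} for the Betti numbers. We exclude the second by induction on $r$, using the subvarieties $X_{n-2,r-1}\subseteq X_{n,r}$ and the incidence correspondence with $Z$. Such subvarieties and correspondences also appear in the study of the Albanese variety in \cite{Cheng1}.

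\subsubsection{}
The parity of $n$ is essential to the argument. For even $n$ the degree $m$ is even, and a statement like Theorem B would not exclude a Hodge structure of type $(m/2,m/2)$. We do not decide the lifting problem in that case, which does not arise for the Bruhat--Tits strata above.

\subsection{Structure of the paper}
In \S\ref{sec:DL} we introduce the varieties $X_{n,r}$ and determine their cohomology groups. In \S\ref{sec:rigidity} we study the cup product and prove Theorem B. In \S\ref{sec:lifting} we deduce Theorem A and its corollaries.

\section{Unitary Deligne--Lusztig varieties}\label{sec:DL}

From now on $n\ge3$ is odd and $1\le r<n/2$, so $m=n-2r$ is odd and positive. Tate twists are omitted.

\subsection{The variety $X_{n,r}$}\label{subsec:X}
Let $V_0=\FF_{q^2}^n$ and $V=V_0\otimes k$, equipped with the form $(x,y)=\sum x_iy_i^q$. Let $G=\UU(V_0)$ be the finite unitary group. For a subspace $U\subseteq V$ put $U^\perp=\{x:(x,U)=0\}$. Note that $(v,x)=(x,v)^q$ for $v\in V_0$ and $x\in V$.

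Let $\mathcal S$ be the tautological subbundle on $\Gr(r,V)$, and let $\mathcal S^{(q)}$ be its Frobenius pullback. We define $X=X_{n,r}$ as the zero scheme of the map $\mathcal S\otimes\mathcal S^{(q)}\to\mathcal O$ given by the form. It parametrizes the totally isotropic $r$-dimensional subspaces $S\subseteq V$, and $X_{n,1}$ is the hypersurface $Z$ of \eqref{eq:fermat}. For a basis $v_1,\dots,v_r$ of a subspace of $V$ we have
$$\Big(\sum_i s_iv_i,\sum_j s_jv_j\Big)=\sum_{i,j}s_is_j^q\,(v_i,v_j).$$
The monomials $s_is_j^q$ are distinct, so $X$ is the Fano scheme of $(r-1)$-planes in $Z$. By \cite[Theorem A]{Cheng1}, it is smooth and irreducible, with
\begin{equation}\label{eq:canonical}
\dim X=rm,\qquad \omega_X\cong\mathcal O_X\big(r(q+1)-n\big),
\end{equation}
where $\mathcal O_X(1)$ is the Pl\"ucker line bundle. The group $G$ acts on $X$, and its center acts trivially.

\begin{rem}
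The closed Bruhat--Tits strata of \cite{VW} parametrize the subspaces $U\subseteq V$ of dimension $d+1$ with $U^\perp\subseteq U$, where $n=2d+1$ and $q=p$. As in \cite[\S4.2]{LZ}, the space $U^\perp$ is the annihilator of the Frobenius twist of $U$ under the bilinear form $\sum x_iy_i$. Hence sending $U$ to its annihilator under this bilinear form identifies the stratum with $X_{2d+1,d}$.
\end{rem}

\subsection{Unipotent representations}
The irreducible unipotent representations $\rho_\lambda$ of $G$ are indexed by the partitions $\lambda$ of $n$, with $\rho_{(n)}$ trivial. Up to sign, their dimensions are obtained from the hook formula for $\GL_n(\FF_u)$ by substituting $u=-q$ (\cite{LSr}). Write $\rho_j:=\rho_{(n-j,j)}$. We will use
\begin{equation}\label{eq:dims}
w:=\dim\rho_1=\frac{q^n-q}{q+1},\qquad
\dim\rho_2=\frac{q^2(q^n+1)(q^{n-3}-1)}{(q+1)(q^2-1)}\quad(n\ge5),
\end{equation}
and
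\begin{equation}\label{eq:dim3}
\dim\rho_3=\frac{q^3(q^n+1)(q^{n-1}-1)(q^{n-5}-1)}{(q+1)(q^2-1)(q^3+1)}\quad(n\ge7).
\end{equation}

\subsection{Lusztig's formula}
Let $\mathcal B$ be the variety of complete flags in $V$. The unitary Frobenius acts on it by $F(V_\bullet)_i=V_{n-i}^\perp$. For $y\in\fS_n$, let $X(y)\subseteq\mathcal B$ be the locus of flags in relative position $y$ with their image under $F$.

Let $\mathcal H$ be the Hecke algebra of $\fS_n$ over $\QQ(u^{1/2})$, with standard basis $(T_y)$ and quadratic relations $(T_s+1)(T_s-u)=0$. Let $y_0\in\fS_n$ be the longest element. Adjoin an element $\gamma$ with $\gamma^2=1$ and $\gamma T_y\gamma=T_{y_0yy_0}$. The simple $\mathcal H$-modules $E_\lambda$ are indexed by the partitions of $n$. The central element $T_{y_0}^2$ acts on $E_\lambda$ by $u^{\binom n2+c(\lambda)}$, where $c(\lambda)$ is the sum of the contents of $\lambda$ (\cite[Theorem 9.2.2]{GP}). So we may let $\gamma$ act on $E_\lambda$ by
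\begin{equation}\label{eq:gamma}
\gamma=u^{-(\binom n2+c(\lambda))/2}\,T_{y_0}.
\end{equation}

Suppose that the Schubert variety of $z\in\fS_n$ is smooth, and let $\overline{X(z)}=\bigcup_{y\le z}X(y)$. Then there is an identity of virtual representations of $G$ with coefficients in $\QQ(u^{1/2})$,
\begin{equation}\label{eq:lusztig}
\sum_i(-1)^iu^{i/2}\,H^i(\overline{X(z)})=\sum_\lambda\pm\Tr\Big(\gamma\sum_{y\le z}T_y,\ E_\lambda\Big)\rho_\lambda,
\end{equation}
where each sign depends only on $\lambda$. This is \cite[Theorem 3.8]{Lusztig} (see also \cite[\S3.3]{DMR}), combined with the fact that the unipotent almost characters of $G$ are the $\pm\rho_\lambda$ (\cite{LSr}).

\subsection{The cohomology of $X_{n,r}$}

\begin{prop}\label{prop:cohomology}
For every $i$ there is an isomorphism of representations of $G$,
$$H^i(X)\cong\bigoplus_{j=0}^r\rho_j\otimes H^{i-jm}\big(\Gr(r-j,\,r-j+m)\big),$$
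where $G$ acts trivially on the cohomology of the Grassmannians.
\end{prop}

\begin{proof}
Let $\fS_P$ and $\fS_Q$ be the stabilizers in $\fS_n$ of $\{1,\dots,r\}$ and $\{1,\dots,n-r\}$. The preimage $Y\subseteq\mathcal B$ of $X$ is defined by $V_r\subseteq F(V_\bullet)_{n-r}$. So $Y$ is the union of the $X(y)$ with $y\in\fS_P\fS_Q$. The corresponding Schubert variety consists of the flags whose member of dimension $n-r$ contains a fixed $r$-dimensional subspace. It is smooth, so \eqref{eq:lusztig} applies to $Y$.

Let $x_P$ and $x_Q$ be the sums of the $T_y$ over $\fS_P$ and $\fS_Q$. Let $\pi_P$ and $\pi_{PQ}$ be the Poincar\'e polynomials in $u$ of $\fS_P$ and $\fS_P\cap\fS_Q$. Then $e=x_P/\pi_P$ is an idempotent, and
$$\sum_{y\in\fS_P\fS_Q}T_y=\frac{x_Px_Q}{\pi_{PQ}},\qquad x_Q=\gamma x_P\gamma,\qquad\frac{\pi_P}{\pi_{PQ}}=\qbin{n-r}{r},$$
where the brackets denote Gaussian binomial coefficients in $u$. The map $Y\to X$ is an iterated projective bundle. Hence the left side of \eqref{eq:lusztig} for $Y$ is $\pi_P$ times the same expression for $X$. It follows that
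\begin{equation}\label{eq:X}
\sum_i(-1)^iu^{i/2}H^i(X)=\sum_\lambda\pm\qbin{n-r}{r}\Tr(e\gamma e,E_\lambda)\,\rho_\lambda.
\end{equation}
The space $eE_\lambda$ is a line if $\lambda=(n-j,j)$ with $0\le j\le r$, and is zero otherwise.

To find the scalar by which $eT_{y_0}e$ acts on this line, we may specialize $u$ to prime powers. Then $e\mathcal He$ acts on the functions on the set of $r$-dimensional subspaces of $\FF_u^n$. The element $eT_{y_0}e$ is a multiple of the adjacency operator of the Kneser graph, in which two subspaces are adjacent when they intersect trivially. On the constituent indexed by $(n-j,j)$, this adjacency operator has the eigenvalue
$$\theta_j=(-1)^ju^{r(r-j)+\binom j2}\qbin{n-r-j}{r-j}$$
(see \cite{LW}). Since $T_{y_0}$ acts on constant functions by $u^{\binom n2}$, the required scalar is $u^{\binom n2}\theta_j/\theta_0$.

For $\lambda=(n-j,j)$ we have $\binom n2-c(\lambda)=j(n-j+1)$. By \eqref{eq:gamma}, the coefficient of $\rho_j$ in \eqref{eq:X} is therefore
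$$\pm u^{j(n-j+1)/2-rj+\binom j2}\qbin{n-r-j}{r-j}=\pm u^{jm/2}\qbin{r-j+m}{r-j}.$$
The last bracket is the Poincar\'e polynomial of $\Gr(r-j,r-j+m)$. We conclude by comparing the coefficients of $u^{i/2}$, the signs being determined because multiplicities are non-negative.
\end{proof}

Since $m$ is odd and Grassmannians have cohomology only in even degrees, we obtain the following.

\begin{cor}\label{cor:low}\leavevmode
\begin{enumerate}
\item $H^m(X)\cong\rho_1$. The only non-zero cohomology group of $Z$ of odd degree is $H^{n-2}(Z)\cong\rho_1$.
\item If $r\ge2$, then $H^{2m}(X)\cong H^{2m}(X)^G\oplus\rho_2$.
\item If $r\ge3$, then $H^{3m}(X)\cong\rho_1^{\oplus a}\oplus\rho_3$ for some $a\le\binom{n-r-1}{r-1}\le2^{n-4}$.\qed
\end{enumerate}
\end{cor}

We put $W:=H^m(X)$. By (1) and Poincar\'e duality on $Z$, the representation $W$ has a non-degenerate $G$-invariant alternating form $\langle\cdot,\cdot\rangle$. By Schur's lemma, every $G$-invariant bilinear form on $W$ is a multiple of it. We write $\Sp(W)$ for its isometry group.

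\section{Rigidity of the cup product}\label{sec:rigidity}

\subsection{Restriction to the subvarieties $D_L$}
In this subsection $r\ge2$, so $n\ge5$. By a \emph{rational isotropic line} we mean a line $L\subseteq V$ spanned by an isotropic vector of $V_0$. The group $G$ permutes these lines transitively, by Witt's theorem. The quotient $L^\perp/L$ comes from a Hermitian space of dimension $n-2$ over $\FF_{q^2}$, and $S\mapsto S/L$ gives an isomorphism
$$D_L:=\{S\in X:L\subseteq S\}\cong X_{n-2,r-1}.$$
The integer $m$ is the same for $D_L$ as for $X$, and $D_L$ has codimension $m$ in $X$.

Let $Z'\cong X_{n-2,1}$ be the variety of totally isotropic $2$-dimensional subspaces $\Lambda$ containing $L$. Let
$$\widetilde C=\{(x,\Lambda)\in Z\times Z':x\subseteq\Lambda\},$$
with projections $f:\widetilde C\to Z$ and $b:\widetilde C\to Z'$. The map $b$ is a $\PP^1$-bundle.

\begin{lem}\label{lem:cone}
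The map $\tau:=b_*f^*:H^{n-2}(Z)\to H^{n-4}(Z')$ is surjective.
\end{lem}

\begin{proof}
The image of $f$ is the cone $C=Z\cap\PP(L^\perp)$ with vertex $L$. The map $b_*$ is surjective by the projective bundle formula. So it suffices to prove that both maps
$$H^{n-2}(Z)\to H^{n-2}(C)\to H^{n-2}(\widetilde C)$$
are surjective.

Choose isotropic vectors $v,v'\in V_0$ with $L=kv$ and $(v',v)=1$. Let $V'$ be the orthogonal complement of their span. Every point of $Z\setminus C$ has a unique representative $v'+y+tv$ with $y\in V'$ and $t\in k$. Thus
$$Z\setminus C\cong\{(y,t)\in V'\times\mathbb A^1:t+t^q+(y,y)=0\}.$$
Let $N\subseteq G$ be the group of transvections $x\mapsto x+a(x,v)v$ with $a+a^q=0$. It acts trivially on $C$, and it acts on $Z\setminus C$ by $t\mapsto t+a$, with quotient $V'$. Hence the connecting map $H^{n-2}(C)\to H_c^{n-1}(Z\setminus C)$ takes values in
$$H_c^{n-1}(Z\setminus C)^N=H_c^{n-1}(\mathbb A^{n-2}).$$
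This group is zero because $n\ge5$. So the first map is surjective.

The map $\widetilde C\to C$ contracts a section $E\cong Z'$ to the vertex, and is an isomorphism elsewhere. We have $H^{n-2}(E)=0$ by Corollary \ref{cor:low}(1) applied to $Z'$. Therefore $H^{n-2}_c(\widetilde C\setminus E)\to H^{n-2}(\widetilde C)$ is surjective. It factors through $H^{n-2}(C)$, so the second map is surjective.
\end{proof}

\begin{prop}\label{prop:restriction}
The restriction map $W=H^m(X)\to H^m(D_L)$ is surjective and is not injective.
\end{prop}

\begin{proof}
It is not injective, since $\dim H^m(D_L)=(q^{n-2}-q)/(q+1)<w$.

For any $r\ge1$, consider the incidence variety $P=\{(x,S)\in Z\times X:x\subseteq S\}$, with projections $\epsilon:P\to Z$ and $\pi:P\to X$. The map $\pi$ is a $\PP^{r-1}$-bundle. We obtain a $G$-equivariant map
$$c:=\pi_*\epsilon^*:H^{n-2}(Z)\to H^m(X).$$
For $r\ge2$, let $P'=\{(\Lambda,S)\in Z'\times D_L:\Lambda\subseteq S\}$, and let $\epsilon',\pi',c'$ be the corresponding maps for $D_L$. We claim that
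\begin{equation}\label{eq:cylinder}
c(\alpha)|_{D_L}=c'(\tau\alpha),\qquad\alpha\in H^{n-2}(Z).
\end{equation}
The variety $\widetilde P=\widetilde C\times_{Z'}P'$ of chains $x\subseteq\Lambda\subseteq S$ is smooth and projective. Forgetting $\Lambda$ defines a birational morphism $\widetilde P\to\pi^{-1}(D_L)$, because $\Lambda=x+L$ whenever $x\ne L$. Pushforward along a projective bundle commutes with base change. Together with the projection formula, this shows that $c(\alpha)|_{D_L}$ is obtained by pulling $\alpha$ back to $\widetilde P$ and pushing it forward to $D_L$. Now $\widetilde P\to P'$ is the base change of $b$ along $\epsilon'$. So the pushforward to $P'$ is $\epsilon'^*(\tau\alpha)$, and applying $\pi'_*$ gives \eqref{eq:cylinder}.

We show by induction on $r$ that $c$ is surjective. For $r=1$ it is the identity. For $r\ge2$, the map $c'\circ\tau$ is surjective by induction and Lemma \ref{lem:cone}, and its target is non-zero. Hence $c\neq0$ by \eqref{eq:cylinder}, and $c$ is surjective because $W$ is irreducible. Finally, \eqref{eq:cylinder} and the surjectivity of $c'\circ\tau$ show that the restriction map is surjective.
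\end{proof}

\subsection{Non-vanishing of products}
Write $W^j\subseteq H^{jm}(X)$ for the span of all products of $j$ elements of $W$.

\begin{prop}\label{prop:products}
For every $r\ge1$ we have $W^{2r}\ne0$.
\end{prop}

\begin{proof}
We use induction on $r$. The case $r=1$ is Poincar\'e duality. Let $r\ge2$, and let $\delta_L\in H^{2m}(X)$ be the class of $D_L$. By induction and Proposition \ref{prop:restriction}, the space $W^{2r-2}$ has non-zero image in $H^{(2r-2)m}(D_L)$. This is the top cohomology group of $D_L$, so
\begin{equation}\label{eq:nonzero}
W^{2r-2}\cdot\delta_L\ne0.
\end{equation}
In particular $W^2$ has non-zero restriction to $D_L$.

We first show that $W^2$ is not contained in $H^{2m}(X)^G$. Otherwise, by the uniqueness of the invariant bilinear form, there is a class $\eta$ with
$$\alpha\beta=\langle\alpha,\beta\rangle\,\eta\qquad\text{for all }\alpha,\beta\in W.$$
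By Proposition \ref{prop:restriction} we can choose $\alpha\ne0$ with $\alpha|_{D_L}=0$. Choosing $\beta$ with $\langle\alpha,\beta\rangle=1$ gives $\eta|_{D_L}=0$. Then $W^2$ restricts to zero on $D_L$, a contradiction.

By Corollary \ref{cor:low}(2), the subrepresentation $W^2$ therefore contains the summand $\rho_2$ of $H^{2m}(X)$. The classes $\delta_L$ form a single $G$-orbit, so they all have the same component in $H^{2m}(X)^G$. Hence
$$\delta_L-\delta_{L'}\in W^2$$
for any two rational isotropic lines $L$ and $L'$.

Now suppose that $W^{2r}=0$. Then $\xi\delta_L=\xi\delta_{L'}$ for all $\xi\in W^{2r-2}$. If $\alpha\in W$ restricts to zero on some $D_{L'}$, then $\alpha\delta_{L'}=0$ by the projection formula, and so
$$\alpha\cdot W^{2r-3}\cdot\delta_L=0.$$
As $L'$ varies, these classes $\alpha$ span a non-zero $G$-stable subspace of $W$, which must be $W$ itself. This contradicts \eqref{eq:nonzero}.
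\end{proof}

\subsection{Proof of the finiteness}
Recall that $\nu=2$ if $q\ge3$ and $\nu=3$ if $q=2$. Assume $r\ge\nu$, and put
$$K:=\ker\big(\textstyle\bigwedge^\nu W\to H^{\nu m}(X)\big).$$
Let $\bigwedge^\nu_0W$ be the kernel of the contraction $\bigwedge^\nu W\to\bigwedge^{\nu-2}W$ with $\langle\cdot,\cdot\rangle$. It is an irreducible representation of $\Sp(W)$, of dimension $\binom w\nu-\binom w{\nu-2}$. It contains the exterior product of any $\nu$ pairwise orthogonal vectors.

\begin{lem}\label{lem:count}
We have $K\cap\bigwedge^\nu_0W\ne0$.
\end{lem}

\begin{proof}
Suppose first that $q\ge3$. The $G$-invariants of $\bigwedge^2W$ form a line complementary to $\bigwedge^2_0W$. So the cup product maps $\bigwedge_0^2W$ into the summand $\rho_2$ of $H^{2m}(X)$. Put $s=(q^{n-1}-1)/(q^2-1)$. By \eqref{eq:dims} we have $w=q(q-1)s$, and
$$\dim\textstyle\bigwedge^2_0W=(w+1)\big(\binom q2s-1\big)>(w+1)(s-1)=\dim\rho_2.$$

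Now suppose that $q=2$, so that $n\ge7$ and $w\ge42$. Substituting $2^n=3w+2$ into \eqref{eq:dim3} gives $\dim\rho_3=w(w+1)(w-10)/24$. We also have $\dim\bigwedge_0^3W=w(w+1)(w-4)/6$. Since $2^{n-4}<w$, Corollary \ref{cor:low}(3) yields
$$\dim{\textstyle\bigwedge_0^3W}-\dim H^{3m}(X)>\frac{w(w+1)(w-2)}8-w^2>0.$$
In both cases the cup product cannot be injective on $\bigwedge_0^\nu W$.
\end{proof}

\begin{thm}\label{thm:B}
If $r\ge\nu$, then the stabilizer of $K$ in $\SL(W)$ is finite.
\end{thm}

\begin{proof}
The stabilizer is a closed subgroup normalized by $G$, and so is its identity component $A$. Suppose that $A\ne1$. Then $A$ contains $\Sp(W)$, by Lemma \ref{lem:group} below. By Lemma \ref{lem:count} and irreducibility, $K$ contains all of $\bigwedge_0^\nu W$. Thus the product of any $\nu$ pairwise orthogonal elements of $W$ is zero.

Choose a basis of $W$ which is the union of bases of two Lagrangian subspaces. Among any $2\nu-1$ basis vectors, at least $\nu$ lie in the same Lagrangian. Hence $W^{2\nu-1}=0$. Since $2\nu-1<2r$, this contradicts Proposition \ref{prop:products}.
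\end{proof}

\begin{lem}\label{lem:group}
Let $n\ge5$. Let $A\subseteq\SL(W)$ be a non-trivial connected closed subgroup normalized by the image of $G$. Then $A\supseteq\Sp(W)$.
\end{lem}

\begin{proof}
Let $\Gamma=\PSU_n(q)$, a non-abelian simple group. By the theorem of Landazuri--Seitz \cite{LS}, for odd $n\ge5$ every non-trivial projective representation of $\Gamma$ in characteristic zero has dimension at least $(q^n-q)/(q+1)=w$. We use this in two forms.
\begin{enumerate}
\item[(a)] Every homomorphism $\Gamma\to\PGL_d(\CC)$ with $d<w$ is trivial.
\item[(b)] Every action of $\Gamma$ on a set with at most $w$ elements is trivial.
\end{enumerate}
Here (b) follows by applying (a) to the permutation representation modulo its constant functions.

The special unitary group acts on $W$ through $\Gamma$. This action is non-trivial, since otherwise the irreducible representation $W$ would factor through an abelian quotient of $G$. As $\dim W=w$, the bound shows that $W$ is irreducible under $\Gamma$.

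\emph{Step 1: $A$ acts irreducibly on $W$.} The fixed space of the unipotent radical of $A$ is non-zero and $\Gamma$-stable, hence equal to $W$. So $A$ is reductive. By (b), each isotypic component of $W$ under $A$ is $\Gamma$-stable, so there is only one. Write $W=W_1\otimes W_2$, where $A$ acts irreducibly on $W_1$ and trivially on $W_2$. We have $\dim W_1>1$, since $\SL(W)$ contains only finitely many scalars.

The group $\Gamma$ normalizes the algebra $\End(W_1)$ spanned by $A$, and also its commutant $\End(W_2)$. This gives homomorphisms $\Gamma\to\PGL(W_i)$. If $\dim W_2>1$, both are trivial by (a). Then $\Gamma$ acts on $W$ by scalars, which is absurd. Hence $A$ is irreducible. Its center consists of scalars, so $A$ is semisimple.

\emph{Step 2: $A$ is almost simple.} Write $W=W_1\otimes\cdots\otimes W_s$ according to the almost simple factors of $A$. Each $W_i$ has dimension at least $2$, so $s<w$. By (b), the group $\Gamma$ normalizes each factor, and we obtain homomorphisms $\Gamma\to\PGL(W_i)$. If $s>1$, they are all trivial by (a), which gives the same contradiction.

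\emph{Step 3: $A$ is a classical group in its standard representation.} The outer automorphism group of $A$ is solvable, so conjugation defines a homomorphism $\Gamma\to A^{\mathrm{ad}}$. It is non-trivial by Schur's lemma. Every non-trivial irreducible representation of the simply connected cover of $A$ thus gives a non-trivial projective representation of $\Gamma$, and has dimension at least $w$. In other words, $W$ is a non-trivial representation of smallest dimension of the simple Lie algebra of $A$.

For the exceptional types the smallest dimensions are $7$, $26$, $27$, $56$ and $248$. The values of $w$ not exceeding $248$, for odd $n\ge5$, are $10$, $42$, $60$, $170$ and $204$. So $A$ is of classical type. It is therefore either $\SL(W)$, or the identity component of the isometry group of a non-degenerate symmetric or alternating form $\beta$ on $W$.

In the second case $\Gamma$ preserves $\beta$ up to scalars. Being perfect, it preserves $\beta$. Since $W$ is irreducible under $\Gamma$, the form $\beta$ is proportional to $\langle\cdot,\cdot\rangle$, and $A=\Sp(W)$.
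\end{proof}

\section{The lifting criterion}\label{sec:lifting}

\subsection{The Hodge-theoretic obstruction}
We begin with a standard observation.

\begin{lem}\label{lem:specialization}
A smooth proper $k$-variety which lifts to characteristic zero is of K\"ahler type.
\end{lem}

\begin{proof}
By smooth and proper base change, its cohomology algebra is isomorphic to that of the geometric generic fiber of the lift. This fiber descends to a finitely generated field of characteristic zero, which embeds into $\CC$. The lemma follows from the invariance of \'etale cohomology under extensions of algebraically closed fields, and the comparison with singular cohomology.
\end{proof}

For a smooth proper $k$-variety $Y$, let $K(Y)$ be the kernel of $\bigwedge^\nu H^m(Y)\to H^{\nu m}(Y)$.

\begin{prop}\label{prop:obstruction}
Assume $r\ge\nu$. Let $Y$ be a smooth proper $k$-variety. Suppose there is a linear isomorphism $H^m(Y)\cong W$ carrying $K(Y)$ onto $K$. Then $Y$ is not of K\"ahler type, and does not lift to characteristic zero.
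\end{prop}

\begin{proof}
Suppose that $H^*(Y)\cong H^*(M,\CC)$, where $M$ is compact K\"ahler or a smooth proper complex variety. Let $t\in\CC^\times$ act on $H^{a,b}(M)$ by $t^{a-b}$. The Hodge decomposition is compatible with the cup product, so this is an action by graded algebra automorphisms. It induces a homomorphism $\CC^\times\to\GL(W)$ whose image stabilizes $K$.

The image lies in $\SL(W)$ by Hodge symmetry. It is infinite, because $W\ne0$ and $a\ne b$ whenever $a+b=m$. This contradicts Theorem \ref{thm:B}. The last assertion follows from Lemma \ref{lem:specialization}.
\end{proof}

\subsection{Proof of the criterion}

\begin{thm}\label{thm:A}
If $r=1$ or $r=q=2$, then $X_{n,r}$ has a smooth projective lift over the Witt vectors of $k$. In all other cases it is not of K\"ahler type, and does not lift to characteristic zero.
\end{thm}

\begin{proof}
The second assertion is Proposition \ref{prop:obstruction} with $Y=X$. If $r=1$, the equation \eqref{eq:fermat} defines a smooth hypersurface over $\ZZ_p$.

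If $r=q=2$, let $\mathcal X$ be the scheme of lines on the Fermat cubic in $\PP^{n-1}_{\ZZ_p}$. It is the zero scheme of a section of the rank $4$ bundle $\operatorname{Sym}^3\mathcal S^\vee$ on $\Gr(2,n)_{\ZZ_p}$. By \S\ref{subsec:X}, its geometric special fiber is $X_{n,2}$, which is smooth of codimension $4$. By the Jacobian criterion, $\mathcal X$ is smooth over $\ZZ_p$ along its special fiber. Since $\mathcal X$ is proper, it is smooth everywhere.
\end{proof}

Together with Lemma \ref{lem:specialization}, this proves Theorem A.

\begin{rem}
If $r\ge\nu$ and $n\ne r(q+1)$, then $X$ has no flat formal lift over a complete discrete valuation ring of mixed characteristic either. Indeed, $\omega_X$ or its inverse is ample by \eqref{eq:canonical}, so Grothendieck's existence theorem would algebraize such a lift.
\end{rem}

\subsection{Birational models and further examples}

\begin{cor}\label{cor:birational}
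Let $X=X_{2d+1,d}$ with $d\ge\nu$. Let $Y$ be a smooth proper $k$-variety with a dominant rational map to $X$, and assume that $b_1(Y)=b_1(X)$. Then $Y$ is not of K\"ahler type. In particular, no smooth proper variety birational to $X$ lifts to characteristic zero.
\end{cor}

\begin{proof}
Here $m=1$. Let $X\to J$ be the Albanese map, which identifies $H^1(J)$ with $W$. The rational map from the smooth variety $Y$ to the abelian variety $J$ extends to a morphism.

By de Jong's theorem \cite{deJong}, there is a smooth projective variety $Y'$ mapping onto the closure of the graph of $Y\dashrightarrow X$. It maps onto both $X$ and $Y$, compatibly with the maps to $J$. The pullbacks from $H^*(X)$ and $H^*(Y)$ to $H^*(Y')$ are injective. Hence $H^1(J)\to H^1(Y)$ is injective, and it is bijective by the assumption on $b_1$. Under these identifications, both $K$ and $K(Y)$ equal the kernel of $\bigwedge^\nu H^1(J)\to H^\nu(Y')$. So Proposition \ref{prop:obstruction} applies. The last assertion follows because $b_1$ is a birational invariant of smooth proper varieties.
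\end{proof}

\begin{cor}\label{cor:fano}
Let $p$ be any prime, and let $q\ge3$ be a power of $p$.
\begin{enumerate}
\item The variety $X_{2q+3,2}$ is a smooth Fano variety of dimension $4q-2$ and Picard number one, and it is not of K\"ahler type.
\item Let $n>3(q+1)$ be odd. A general anticanonical divisor $Y\subseteq X_{n,3}$ is a smooth projective variety with $\omega_Y\cong\mathcal O_Y$, $b_1(Y)=0$ and Picard number one, and it is not of K\"ahler type.
\end{enumerate}
\end{cor}

\begin{proof}
In both cases $m\ge3$, so $b_1(X)=0$ and $b_2(X)=1$ by Proposition \ref{prop:cohomology}. Moreover $\omega_X^{-1}$ is very ample by \eqref{eq:canonical}. Part (1) now follows from Theorem \ref{thm:A}.

In (2), the divisor $Y$ is smooth by Bertini's theorem, and $\omega_Y$ is trivial by adjunction. We have $\dim Y=3m-1>2m$. By the weak Lefschetz theorem, $H^i(X)\to H^i(Y)$ is an isomorphism for $i\le2m$. This gives $b_1(Y)=0$ and $b_2(Y)=1$. Since $\nu=2$, it also identifies the pair $(H^m(Y),K(Y))$ with $(W,K)$, and Proposition \ref{prop:obstruction} applies.
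\end{proof}

\end{document}
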